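\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\qed}{\hspace*{\fill} \rule{7pt}{7pt}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\title{Short Disjoint Paths and Small Topological Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By deleting an $\epsilon$-fraction of the vertices of an $n$-vertex graph, one can ensure that any two vertices that remain connected are joined by a path of length $O(\log n)$. We prove that this classical fact extends to any fixed number of disjoint paths. For every $k$ and $\epsilon>0$, every $n$-vertex graph $G$ has a set $X$ of at most $\epsilon n$ vertices such that any $k$ pairs of vertices that can be joined by disjoint paths in $G-X$ can be joined in $G$ by disjoint paths of total length $O(\log n)$. The result also holds with arbitrary vertex weights.

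We use it to settle two conjectures of Shapira and Sudakov. If one has to remove $\epsilon n$ edges from $G$ in order to destroy all topological $K_t$-minors, then $G$ has a topological $K_t$-minor of order $O(\log n)$. In particular, such a minor appears as soon as the number of edges exceeds the extremal number by $\epsilon n$. The logarithmic bound is tight in all of these statements.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Disjoint paths and the main results}

Graphs in this paper are finite and simple. The \emph{order} of a graph is its number of vertices, and the \emph{length} of a path is its number of edges. Logarithms are to base $2$, and $n\ge2$ throughout. A \emph{weighted graph} is a graph $G$ with a non-negative weight $w(v)$ on each vertex. We write $w(X)$ for the total weight of a set $X$, and $w(G)$ for $w(V(G))$.

Low diameter decompositions \cite{Aw,LR,LS} are among the basic tools of graph theory and algorithms. They allow one to delete an $\epsilon$-fraction of the weight of any $n$-vertex graph so that all remaining components have radius $O(\log n)$. After such a deletion, every path can be replaced by a short path with the same ends. It is natural to ask for the same conclusion for several \emph{disjoint} paths, since these are the building blocks of minors and subdivisions. Small radius is of no help here. A wheel has radius $1$, yet if one path occupies the hub, then a second path between opposite vertices of the rim must have linear length.

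A \emph{linkage} is a collection of vertex disjoint paths, where a path may consist of a single vertex. Two linkages are \emph{equivalent} if their paths have the same pairs of ends. Our main result is the following.

\begin{theo}\label{theo:main}
For every integer $k\ge1$ and every $\epsilon>0$ there is $C=C(k,\epsilon)$ such that every weighted $n$-vertex graph $G$ has a set of vertices $X$ with $w(X)\le\epsilon w(G)$ and the following property. Every linkage of at most $k$ paths in $G-X$ is equivalent to a linkage in $G$ of order at most $C\log n$.
\end{theo}

No assumption is made on $G$, and a single set $X$ works for all choices of the ends. Bounded degree expanders show that $\log n$ cannot be improved even for $k=1$.

Our motivation comes from the study of small minors. A \emph{subdivision} of $H$, also called a \emph{topological $H$-minor}, is obtained by replacing the edges of $H$ with internally disjoint paths. Write $d(G)=|E(G)|/|V(G)|$. Mader \cite{Ma} proved that graphs with no subdivision of $K_t$ have bounded density. Let $c'(t)$ be the supremum of $d(G)$ over these graphs, and define $c(t)$ in the same way for $K_t$-minors. Bollob\'as and Thomason \cite{BT} and Koml\'os and Szemer\'edi \cite{KS} showed that $c'(t)=\Theta(t^2)$.

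Fiorini, Joret, Theis and Wood \cite{FJTW} asked whether $d(G)\ge c(t)+\epsilon$ forces a $K_t$-minor of order $O(\log n)$. Graphs of logarithmic girth show that no smaller bound is possible. Shapira and Sudakov \cite{SS} obtained the bound $O(\log n\log\log n)$, and Montgomery \cite{Mo} then answered the question in full. These papers played a major role in the development of sublinear expansion; see the survey \cite{Mo2}.

Less is known about subdivisions. Shapira and Sudakov \cite{SS} conjectured that $d(G)\ge c'(t)+\epsilon$ forces a subdivision of $K_t$ of order $O(\log n)$. The method of Kostochka and Pyber \cite{KP} gives this when $d(G)$ is exponential in $t^2$ (see \cite{FJTW}). Montgomery \cite{Mo} proved it when $d(G)\ge(1+\epsilon)c'(t)$ and $t$ is large in terms of $\epsilon$, and left the conjecture itself open. Shapira and Sudakov also raised a stronger conjecture, for both minors and subdivisions, in which density plays no role. Call an $n$-vertex graph \emph{$\epsilon$-far} from a property if at least $\epsilon n$ edges must be removed from it to obtain the property. They conjectured that being $\epsilon$-far from having no subdivision of $K_t$ already forces a subdivision of logarithmic order.

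Theorem \ref{theo:main} implies both conjectures, for every $t$ and in greater generality. Let $\HH$ be a finite non-empty family of graphs, none of which is empty or has an isolated vertex. Call $G$ \emph{$\HH$-free} if it contains no subdivision of a member of $\HH$, and let $c'(\HH)$ be the supremum of $d(G)$ over all $\HH$-free graphs.

\begin{theo}\label{theo:far}
For every such $\HH$ and every $\epsilon>0$ there is $C=C(\HH,\epsilon)$ such that every $n$-vertex graph that is $\epsilon$-far from being $\HH$-free contains a subdivision of a member of $\HH$ of order at most $C\log n$.
\end{theo}

\begin{theo}\label{theo:dense}
With the same $C$, every $n$-vertex graph $G$ with $d(G)\ge c'(\HH)+\epsilon$ contains a subdivision of a member of $\HH$ of order at most $C\log n$.
\end{theo}

A graph has a $K_t$-minor if and only if it contains a subdivision of one of finitely many graphs. Hence the corresponding statements for minors are special cases.

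\subsection{Long paths, proof overview and the key lemma}

The arguments of \cite{SS,Mo} pass to one subgraph that is an expander and is almost as dense as the original graph. This cannot give Theorem \ref{theo:main}, which is a statement about all linkages in almost all of $G$. We make no use of expanders. Instead, we show that $X$ can be chosen so that every long path in $G-X$ runs alongside a clique minor of small radius.

A \emph{$K_r$-model} is a collection of disjoint vertex sets $M_1,\ldots,M_r$, called \emph{branch sets}, that induce connected subgraphs and are pairwise joined by edges. Its \emph{radius} is the largest radius of the graphs $G[M_i]$, and its \emph{order} is $\sum_i|M_i|$. We will need the freedom to decide what it means for a path to be long after $X$ has been chosen. This is the purpose of the next definition.

\begin{definition}[Gauge]\label{def:gauge}
A \emph{gauge} on a path $P$ assigns a non-negative integer $\omega(Q)$ to every subpath $Q$ of $P$, so that
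\begin{enumerate}
\item $\omega(Q)\le1$ whenever $Q$ has at most one edge, and
\item $\omega(Q)\le\omega(Q_1)+\dots+\omega(Q_m)$ whenever every vertex and every edge of $Q$ belongs to one of the subpaths $Q_1,\ldots,Q_m$.
\end{enumerate}
\end{definition}

\begin{lemma}[Key Lemma]\label{lem:key}
For all integers $r,b\ge1$ and every $\epsilon>0$ there are an integer $N\ge1$ and a constant $C$ such that every weighted graph $G$ on at most $n$ vertices has a set $X$ with $w(X)\le\epsilon w(G)$ and the following property. Let $P$ be a path in $G-X$, let $\omega$ be a gauge on $P$, and let $g\ge1$ be an integer with $\omega(P)\ge Ng$. Then there are an integer $g'\ge g$, a subpath $P'$ of $P$ with $\omega(P')\ge bg'$, and a $K_r$-model in $G-V(P')$ of radius at most $C\log n$, such that every subpath $Q$ of $P'$ with $\omega(Q)\ge g'$ has a neighbor in every branch set.
\end{lemma}

\begin{remark}
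Take $\omega$ to be the length. If $G$ has no $K_r$-minor, the lemma says that $G-X$ has no long path, which is known \cite{DDOSRSV,DS}. For arbitrary graphs, long paths cannot be avoided, and the lemma describes where they come from.
\end{remark}

We apply Lemma \ref{lem:key} twice, with two different gauges. The first application proves the weaker form of Theorem \ref{theo:main} in which the new paths may match up their ends in any way. There the gauge comes from the dual of a minimum cost flow problem. We then combine this weaker form with a lemma of Robertson and Seymour \cite{RS}, to show that a clique model of small order is surrounded by a region in which any linkage can be rerouted along short paths. In the second application, the gauge counts how many such regions are needed to cover a path. The key lemma shows that this number is bounded.

The proof of the key lemma is by repeated breadth first layering, a method that goes back to Baker \cite{Ba} and to Klein, Plotkin and Rao \cite{KPR}. Building a new branch set out of shortest paths to the earlier ones is an idea of Andreae \cite{An}, used for decompositions by Abraham et al.\ \cite{AGGNT}. The way we remove these paths and recurse inside a band of layers is modeled on the work of Dvo\v{r}\'ak \cite{Dv} and of Dvo\v{r}\'ak and Sereni \cite{DS} on minor-closed classes.

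\subsection{Organization}

Section \ref{sec:key} contains the proof of Lemma \ref{lem:key}. In Section \ref{sec:weak} we prove the weaker form of Theorem \ref{theo:main}. In Section \ref{sec:main} we upgrade it to the full theorem and deduce Theorems \ref{theo:far} and \ref{theo:dense}. We end in Section \ref{sec:concluding} with further consequences and some open problems. We may and do assume throughout that $\epsilon\le1$.

\section{Proof of the Key Lemma}\label{sec:key}

We begin with two simple claims. The first is the standard low diameter decomposition, whose proof we include for completeness.

\begin{claim}\label{clm:ldd}
For every $0<\delta\le1$, every weighted graph $G$ on at most $n$ vertices has a set $X$ with $w(X)\le\delta w(G)$ such that every component of $G-X$ has radius at most $\frac2\delta\log\frac{2n}\delta$.
\end{claim}

\paragraph{Proof:} If $w(G)=0$, take $X=V(G)$. Otherwise, first move to $X$ all vertices of weight less than $\delta w(G)/2n$. Their total weight is at most $\delta w(G)/2$. While some vertices remain, pick one of them, and let $U_j$ be the ball of radius $j$ around it in the remaining graph. Take the least $j$ with $w(U_{j+1}\setminus U_j)\le\frac\delta2w(U_j)$, add $U_{j+1}\setminus U_j$ to $X$, and remove $U_{j+1}$ from the remaining graph. These steps add at most $\delta w(G)/2$ to the weight of $X$, and the sets $U_j$ so obtained are the components of $G-X$. By the choice of $j$,
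\[
w(G)\ge w(U_j)\ge(1+\delta/2)^j\cdot\delta w(G)/2n\;.
\]
The bound on $j$ follows, as $\log(1+\delta/2)\ge\delta/2$. \qed

\begin{claim}\label{clm:split}
Let $\omega$ be a gauge and let $m,x\ge1$ be integers. If $\omega(Q)\ge2mx$, then $Q$ contains $m$ vertex disjoint subpaths, each of gauge at least $x$.
\end{claim}

\paragraph{Proof:} Let $Q_1$ be the shortest initial segment of $Q$ with $\omega(Q_1)\ge x$. Either $Q_1$ is a single vertex, or it is the union of an edge and a path of gauge at most $x-1$. In both cases $\omega(Q_1)\le x$. The path $Q$ is the union of $Q_1$, one edge, and $Q-V(Q_1)$. So the last of these has gauge at least $2mx-x-1\ge2(m-1)x$, and the claim follows by induction on $m$. \qed

\bigskip

We will construct the branch sets one at a time. To make each new branch set adjacent to the earlier ones, we prove a more general statement, in which the branch sets are required to meet some prescribed sets. Lemma \ref{lem:key} is the case $a=0$.

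\begin{lemma}\label{lem:marked}
For all integers $r,a\ge0$ and $b\ge1$ and every $\epsilon>0$ there are an integer $N\ge1$ and a constant $C$ for which the following holds. Let $G$ be a weighted graph on at most $n$ vertices and let $Y_1,\ldots,Y_a\subseteq V(G)$. Then there is a set $X$ with $w(X)\le\epsilon w(G)$ and the following property. Let $P,\omega,g$ be as in Lemma \ref{lem:key}, and suppose that every subpath of $P$ of gauge at least $g$ meets each of $Y_1,\ldots,Y_a$. Then the conclusion of Lemma \ref{lem:key} holds with a model in which every branch set meets each of $Y_1,\ldots,Y_a$.
\end{lemma}

\paragraph{Proof:} We use induction on $r$. For $r=0$ take $X=\emptyset$, $N=b$, $P'=P$ and $g'=g$. Now let $r\ge1$ and set $h=\lceil3/\epsilon\rceil$. Let $N'$ and $C'$ be the constants supplied by the induction hypothesis for the parameters $r-1$, $a+1$, $b$ and $\epsilon/3h$. Set
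\[
s=(a+1)h\qquad\mbox{and}\qquad N=2(s+1)(N')^h\;.
\]
Choose $C\ge C'$ such that $\frac6\epsilon\log\frac{6n}\epsilon\le C\log n$ for all $n\ge2$.

We first construct $X$. Apply Claim \ref{clm:ldd} with $\delta=\epsilon/3$, and put the resulting set in $X$. Each remaining component $\Gamma$ is now treated separately, as follows. Fix a vertex $z$ from which all of $\Gamma$ is within distance $C\log n$, and let $L_i$ be the set of vertices at distance exactly $i$ from $z$ in $\Gamma$. For each $Y_j$ that meets $\Gamma$, fix a shortest path in $\Gamma$ from $z$ to $Y_j$. Let $S$ consist of $z$ and the vertices of these paths. Note that $S$ has at most $a+1$ vertices in each layer $L_i$.

Choose a residue modulo $h$ for which the layers $L_i$ with $i$ in this residue class have total weight at most $w(\Gamma)/h$, and put these layers in $X$. The other layers fall into \emph{bands}, each consisting of at most $h-1$ consecutive layers. For each layer $L_i$ with $i\ge1$ that belongs to a band, let $H_i$ be the subgraph induced by $L_i$ and all later layers of the same band, with the vertices of $S$ removed. Apply the induction hypothesis to $H_i$ with the $a+1$ sets
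\begin{equation}\label{eq:marks}
Y_1\cap V(H_i),\;\ldots,\;Y_a\cap V(H_i),\;\;L_i\cap V(H_i)\;,
\end{equation}
and put the resulting set in $X$. Every vertex of $G$ belongs to fewer than $h$ of the graphs $H_i$, so
\[
w(X)\le\Big(\frac\epsilon3+\frac1h+h\cdot\frac\epsilon{3h}\Big)w(G)\le\epsilon w(G)\;.
\]

Now let $P,\omega,g$ be as in the statement. Since $P$ avoids $X$, it lies in a single component $\Gamma$ and in a single band of $\Gamma$. In particular, it contains at most $s$ vertices of $S$. By Claim \ref{clm:split}, $P$ has $s+1$ disjoint subpaths of gauge at least $(N')^hg$, and one of these avoids $S$. As $z\in S$, this subpath lies in $H_{i_0}$, where $i_0$ is the least positive index of a layer in the band.

Let $i\ge i_0$ be the largest index in the band for which $H_i$ contains a subpath $P_1$ of $P$ with
\[
\omega(P_1)\ge(N')^{h-(i-i_0)}g\;.
\]
Set $g_1=(N')^{h-(i-i_0)-1}g$. Then $g_1$ is an integer, $g_1\ge g$, and $\omega(P_1)\ge N'g_1$. A subpath of $P_1$ that misses $L_i$ lies in $H_{i+1}$, so by the maximality of $i$ its gauge is less than $g_1$. Hence every subpath of $P_1$ of gauge at least $g_1$ meets $L_i$. It also meets $Y_1,\ldots,Y_a$, because $g_1\ge g$.

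We may therefore use the property guaranteed in $H_i$ for the path $P_1$ and the integer $g_1$. We obtain an integer $g'\ge g_1$, a subpath $P'$ of $P_1$ with $\omega(P')\ge bg'$, and a $K_{r-1}$-model $M_2,\ldots,M_r$ in $H_i-V(P')$ of radius at most $C'\log n$. Each of these branch sets meets all the sets in (\ref{eq:marks}), and has a neighbor in every subpath of $P'$ of gauge at least $g'$. Define
\[
M_1=S\cup L_0\cup\dots\cup L_{i-1}\;.
\]
This set is disjoint from $H_i$, and thus from $P'$ and from $M_2,\ldots,M_r$. It contains a shortest path of $\Gamma$ from $z$ to each of its vertices, so it induces a connected graph of radius at most $C\log n$. Every $Y_j$ meets $P$, hence meets $\Gamma$, hence meets $S\subseteq M_1$. Finally, every vertex of $L_i$ has a neighbor in $M_1$. Since $L_i$ meets each of $M_2,\ldots,M_r$, as well as every subpath of $P'$ of gauge at least $g'$, the sets $M_1,\ldots,M_r$ form the required model. \qed

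\section{A Weaker Result}\label{sec:weak}

In this section we prove the version of Theorem \ref{theo:main} in which the pairing of the ends is not prescribed. An \emph{$A$--$B$ path} is a path, possibly a single vertex, that starts in $A$ and ends in $B$.

\begin{lemma}\label{lem:weak}
For every integer $k\ge1$ and every $\epsilon>0$ there is $C$ such that every weighted graph $G$ on at most $n$ vertices has a set $X$ with $w(X)\le\epsilon w(G)$ and the following property. For all $A,B\subseteq V(G)$ and $j\le k$, if $G-X$ contains $j$ disjoint $A$--$B$ paths, then $G$ contains $j$ disjoint $A$--$B$ paths of total order at most $C\log n$.
\end{lemma}

The proof relies on the following form of minimum cost flow duality.

\begin{claim}\label{clm:dual}
Suppose that $G$ contains $j\ge1$ disjoint $A$--$B$ paths, and let $\ell$ be the least possible total length of such paths. Then there are an integer $\tau$, and integers $\lo(v)\le\hi(v)$ for all $v\in V(G)$, such that
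\begin{enumerate}
\item $\lo(v)\le\hi(u)+1$ whenever $u$ and $v$ are adjacent,
\item $\lo(v)\le0$ for $v\in A$, and $\hi(v)\ge\tau$ for $v\in B$, and
\item $\sum_v\big(\hi(v)-\lo(v)\big)=j\tau-\ell$.
\end{enumerate}
\end{claim}

\paragraph{Proof:} Replace each vertex $v$ by an arc $v^-v^+$ of capacity $1$ and cost $0$. For each ordered pair of adjacent vertices $u,v$, add an arc $u^+v^-$ of cost $1$. Add a source $p$ with arcs of cost $0$ to all $v^-$ with $v\in A$, and a sink $q$ with arcs of cost $0$ from all $v^+$ with $v\in B$. Only the arcs $v^-v^+$ have finite capacity. The minimum cost of a flow of value $j$ from $p$ to $q$ is $\ell$.

By linear programming duality and total unimodularity (see \cite{Sch}), there are integer potentials $\pi$ with $\pi(p)=0$, and integers $y_v\ge0$, with the following properties. Along each arc of infinite capacity, $\pi$ increases by at most the cost of the arc. Also, $\pi(v^+)-\pi(v^-)\le y_v$ for all $v$, and $\ell=j\pi(q)-\sum_vy_v$. Now take $\tau=\pi(q)$, $\lo(v)=\pi(v^-)$ and $\hi(v)=\lo(v)+y_v$. \qed

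\paragraph{Proof of Lemma \ref{lem:weak}:} Apply Lemma \ref{lem:key} with $r=k$, $b=3$ and $\epsilon$, obtaining constants $N,C_0$ and a set $X$. Let $g$ be the least integer larger than $k(2C_0\log n+2)$. Suppose that $G-X$ contains $j$ disjoint $A$--$B$ paths, where $1\le j\le k$, and apply Claim \ref{clm:dual} to $G$. It is enough to show that $\ell<k^2Ng$, so assume the contrary.

We call the integers $1\le\theta\le\tau$ \emph{levels}. A vertex $v$ is \emph{below} $\theta$ if $\hi(v)<\theta$, and \emph{above} $\theta$ if $\lo(v)\ge\theta$. Let $Z_\theta$ be the set of vertices that are neither. No vertex of $A$ is above a level, and no vertex of $B$ is below a level. An edge $uv$ \emph{crosses} $\theta$ if $u$ is below $\theta$ and $v$ is above it. By the first item of Claim \ref{clm:dual}, this forces $\hi(u)=\theta-1$ and $\lo(v)=\theta$. Hence each edge crosses at most one level.

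A vertex $v$ belongs to at most $\hi(v)-\lo(v)$ of the sets $Z_\theta$, so the third item of Claim \ref{clm:dual} gives
\[
\sum_{\theta=1}^\tau\big(j-|Z_\theta|\big)\ge\ell\;.
\]
Thus at least $\ell/j$ levels satisfy $|Z_\theta|<j$. For each of them, one of our $j$ paths in $G-X$ avoids $Z_\theta$. It follows that there are an $A$--$B$ path $P$ in $G-X$ and levels $\theta_1<\dots<\theta_m$, with $m\ge\ell/j^2\ge Ng$, such that $P$ avoids all the sets $Z_{\theta_i}$ and all these sets have size less than $k$.

Define the \emph{position} of a vertex of $P$ to be the number of levels among $\theta_1,\ldots,\theta_m$ that it is above. So a vertex of position $x$ is above $\theta_1,\ldots,\theta_x$ and below $\theta_{x+1},\ldots,\theta_m$. The ends of $P$ have positions $0$ and $m$, and the positions of consecutive vertices differ by at most $1$. For a subpath $Q$ of $P$, let $\omega(Q)$ be the difference between the largest and the smallest position on $Q$. Equivalently, $\omega(Q)$ is the number of levels $\theta_i$ crossed by an edge of $Q$. This is a gauge, and $\omega(P)=m\ge Ng$.

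Lemma \ref{lem:key} now gives $g'\ge g$, a subpath $P'$ with $\omega(P')\ge3g'$, and a $K_k$-model $M_1,\ldots,M_k$. Let $x$ be the smallest position on $P'$. Then $P'$ has a subpath $Q_1$ whose positions are exactly $x,\ldots,x+g'$, and a subpath $Q_2$ whose positions are exactly $x+2g',\ldots,x+3g'$. Both have gauge $g'$, so both have a neighbor in every branch set. Hence for each $i$ there is a path $R_i$ from $Q_1$ to $Q_2$, of length at most $2C_0\log n+2$, whose interior lies in $M_i$.

Let $\theta$ be any of the $g'$ levels $\theta_{x+g'+1},\ldots,\theta_{x+2g'}$. All of $Q_1$ is below $\theta$, and all of $Q_2$ is above it. Since $|Z_\theta|<k$, some $M_i$ avoids $Z_\theta$, and then an edge of $R_i$ crosses $\theta$. As no edge crosses two levels, we get $g'\le k(2C_0\log n+2)<g$, a contradiction. \qed

\section{Proof of Theorem \ref{theo:main}}\label{sec:main}

A \emph{separation} of a graph $H$ is a pair $(A,B)$ of sets with $A\cup B=V(H)$ and no edge between $A\setminus B$ and $B\setminus A$. Its \emph{order} is $|A\cap B|$. Given a set of vertices $T$ and a clique model $M$, we say that $(A,B)$ \emph{separates $T$ from $M$} if $T\subseteq A$ and some branch set of $M$ is contained in $B\setminus A$. Since the branch sets are connected and pairwise adjacent, every branch set that avoids $A\cap B$ is then contained in $B\setminus A$. We will use the following result.

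\begin{lemma}[Robertson and Seymour {\cite[(5.4)]{RS}}]\label{lem:RS}
Let $Z$ be a set of vertices of a graph $H$, and let $M$ be a $K_r$-model in $H$ with $r\ge2|Z|$. Suppose that no separation of order less than $|Z|$ separates $Z$ from $M$. Then for every partition of $Z$ into non-empty sets $Z_1,\ldots,Z_m$ there are disjoint connected subgraphs $H_1,\ldots,H_m$ of $H$ with $V(H_i)\cap Z=Z_i$ for all $i$.
\end{lemma}

We now define the set $X$ of Theorem \ref{theo:main}. Put $\epsilon'=\epsilon/(2k+2)$. We construct induced subgraphs
\[
G=G_0\supseteq G_1\supseteq\dots\supseteq G_{2k+2}\;.
\]
For $0\le i\le2k$, obtain $G_{i+1}$ from $G_i$ by deleting the set given by Lemma \ref{lem:weak} with parameters $2k$ and $\epsilon'$. Let $C_1$ be the constant of that lemma. Obtain $G_{2k+2}$ from $G_{2k+1}$ by deleting the set given by Lemma \ref{lem:key} with $r=6k$, $b=4k+2$ and $\epsilon'$. Let $N$ and $C_2$ be the constants of that lemma. Let $X$ be the set of all deleted vertices, so that $w(X)\le\epsilon w(G)$ and $G-X=G_{2k+2}$. Finally, set
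\[
C_3=48k^2(C_2+1)\qquad\mbox{and}\qquad C_4=2k+C_3+2^{6k}C_1\;.
\]
Fix a linkage $F$ of at most $k$ paths in $G-X$. Let $T$ be the set of ends of its paths, so $|T|\le2k$.

\begin{definition}[Replaceable Set]\label{def:rep}
Let $0\le i\le2k$. A set of vertices $D$ is \emph{$i$-replaceable} if there is a set $J$ of at most $C_4\log n$ vertices such that, for every linkage $F'$ in $G_i$ that is equivalent to $F$, there is an equivalent linkage in $G_i$ with all of its vertices in $(V(F')\setminus D)\cup J$. A set is \emph{replaceable} if it is $i$-replaceable for some $i$.
\end{definition}

The main step is to show that $F$ is almost entirely covered by a bounded number of replaceable sets. Call a subpath of a path of $F$ \emph{good} if it has at most one edge, or if its vertices lie in a single replaceable set.

\begin{lemma}\label{lem:cover}
Every path of $F$ is the union of fewer than $2N$ good subpaths.
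\end{lemma}

We first check that this lemma implies the theorem.

\paragraph{Proof of Theorem \ref{theo:main}:} By Lemma \ref{lem:cover} there are replaceable sets $D_1,\ldots,D_m$, with $m\le2Nk$, that cover all but at most $4Nk$ vertices of $F$. Say that $D_p$ is $i_p$-replaceable with the set $J_p$, and number the sets so that $i_1\ge i_2\ge\dots\ge i_m$. Starting with $F$, apply Definition \ref{def:rep} to $D_1,\ldots,D_m$ in this order. This is possible because $F$ lies in $G_{i_1}$, and the linkage obtained in step $p$ lies in $G_{i_p}\subseteq G_{i_{p+1}}$. The final linkage is equivalent to $F$, and its vertices lie in
\[
\Big(V(F)\setminus\bigcup_pD_p\Big)\cup\bigcup_pJ_p\;.
\]
Its order is therefore at most $4Nk+2NkC_4\log n$. \qed

\bigskip

To prove Lemma \ref{lem:cover}, we show that every small clique model gives rise to a replaceable set.

\begin{claim}\label{clm:rep}
Let $M$ be a $K_{6k}$-model in $G_{2k+1}$ of order at most $C_3\log n$. Then for some $i\le 2k$ there is a separation $(A,B)$ of $G_i$, of order at most $2k$, that separates $T$ from $M$ and for which $B\setminus A$ is $i$-replaceable.
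\end{claim}

\paragraph{Proof:} For $0\le i\le2k+1$, let $\kappa_i$ be the least order of a separation of $G_i$ that separates $T$ from $M$. The separation $(T,V(G_i))$ shows that $\kappa_i\le2k$. A separation of $G_i$ restricts to a separation of $G_{i+1}$, so $\kappa_0\ge\kappa_1\ge\dots\ge\kappa_{2k+1}\ge0$. Hence $\kappa_i=\kappa_{i+1}$ for some $i\le2k$. Fix this $i$ and denote the common value by $\kappa$.

We first find a small subgraph of $G_i$ in which $T$ is as well connected to $M$ as it is in $G_i$. Choose one vertex in each branch set as its \emph{representative}, and let $U$ be any set of $2k$ representatives. We claim that $G_{i+1}$ contains $\kappa$ disjoint $T$--$U$ paths. If not, Menger's theorem gives a separation $(A',B')$ of $G_{i+1}$ of order less than $\kappa\le2k$, with $T\subseteq A'$ and $U\subseteq B'$. One of the $2k$ branch sets represented in $U$ avoids $A'\cap B'$, and therefore lies in $B'\setminus A'$. This contradicts $\kappa_{i+1}=\kappa$.

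By the choice of $G_{i+1}$, it follows that $G_i$ contains $\kappa$ disjoint $T$--$U$ paths of total order at most $C_1\log n$. Let $J$ consist of $T$, the vertices of $M$, and the vertices of these paths for all choices of $U$. Then $J\subseteq V(G_i)$ and $|J|\le C_4\log n$. Moreover,
\begin{equation}\label{eq:J}
\mbox{no separation of $G[J]$ of order less than $\kappa$ separates $T$ from $M$.}
\end{equation}
Indeed, such a separation $(A',B')$ would have at least $4k$ branch sets inside $B'\setminus A'$. Choosing $U$ among their representatives, we would get $\kappa$ disjoint paths in $G[J]$ that all meet $A'\cap B'$.

Now let $(A,B)$ be a separation of $G_i$ of order $\kappa$ that separates $T$ from $M$. Put $Z=A\cap B$ and $D=B\setminus A$. Applying (\ref{eq:J}) to the separation $(A\cap J,B\cap J)$ shows that $Z\subseteq J$. Let $H=G[B\cap J]$. The branch sets of $M$ that avoid $Z$ lie in $D$, and they form a clique model $M'$ in $H$ with at least $4k\ge2|Z|$ branch sets. If a separation $(A',B')$ of $H$ of order less than $|Z|$ separated $Z$ from $M'$, then $((A\cap J)\cup A',B')$ would be a separation of $G[J]$ of the same order that separates $T$ from $M$, contrary to (\ref{eq:J}). So Lemma \ref{lem:RS} applies to $H$, $Z$ and $M'$.

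We can now verify that $D$ is $i$-replaceable. Let $F'$ be a linkage in $G_i$ that is equivalent to $F$. Partition $Z$ into the non-empty sets $Z\cap V(P)$, where $P$ is a path of $F'$, together with the set $Z\setminus V(F')$ if it is non-empty. Let $H_P\subseteq H$ be the connected subgraph that Lemma \ref{lem:RS} provides for the class $Z\cap V(P)$.

Keep every path of $F'$ that avoids $D$. Suppose that a path $P$ of $F'$ meets $D$. Its ends lie in $T\subseteq A$, and all neighbors of $D$ in $G_i-D$ lie in $Z$. So every component of $P-D$ contains a vertex of $Z\cap V(P)$. Hence $(P-D)\cup H_P$ is connected and contains both ends of $P$, and we replace $P$ by a path in this graph with the same ends. The graphs $H_P$ are pairwise disjoint, and $H_P$ meets $A$ only in $Z\cap V(P)$. Thus we obtain a linkage in $G_i$ that is equivalent to $F'$ and has all of its vertices in $(V(F')\setminus D)\cup J$. \qed

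\paragraph{Proof of Lemma \ref{lem:cover}:} Let $P$ be a path of $F$. For a subpath $Q$ of $P$, let $\omega(Q)$ be the least number of good subpaths of $P$ whose union contains $Q$. This is a gauge. Suppose for a contradiction that $\omega(P)\ge2N$.

By the choice of $G_{2k+2}$, we may apply the property in Lemma \ref{lem:key} with $g=2$. We obtain $g'\ge2$, a subpath $P'$ with $\omega(P')\ge2(2k+1)g'$, and a $K_{6k}$-model in $G_{2k+1}$ of radius at most $C_2\log n$. By Claim \ref{clm:split}, $P'$ contains disjoint subpaths $Q_1,\ldots,Q_{2k+1}$ of gauge at least $g'$. Each of them has a neighbor in every branch set.

We now shrink the model. Fix one edge between every two branch sets, and one edge between every branch set and every $Q_p$. Each branch set contains at most $(6k-1)+(2k+1)=8k$ ends of these edges. Replace it by the union of shortest paths, inside the branch set, from its center to these ends. The result is a $K_{6k}$-model $M$ of order at most $48k^2(C_2\log n+1)\le C_3\log n$, and each $Q_p$ still has a neighbor in every branch set.

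Let $(A,B)$ be the separation given by Claim \ref{clm:rep}. As $|A\cap B|\le2k$, some $Q_p$ avoids $A\cap B$. This path has a neighbor in a branch set that lies in $B\setminus A$, so it is contained in the replaceable set $B\setminus A$. Thus $Q_p$ is good and $\omega(Q_p)=1<g'$, a contradiction. \qed

\bigskip

It remains to derive the two results on subdivisions.

\paragraph{Proof of Theorem \ref{theo:far}:} Write $c=c'(\HH)$, which is finite by Mader's theorem \cite{Ma}. We may assume that $G$ has at most $(c+2)n$ edges. Otherwise, we pass to a spanning subgraph with between $(c+1)n$ and $(c+2)n$ edges. This subgraph is still $\epsilon$-far from being $\HH$-free, since $\epsilon\le1$ and $\HH$-free graphs on $n$ vertices have at most $cn$ edges.

Let $k$ be the maximum of $|V(H)|+|E(H)|$ over $H\in\HH$. Give every vertex a weight equal to its degree, and apply Theorem \ref{theo:main} with $k$ and $\epsilon/(4c+8)$. The resulting set $X$ meets at most $\epsilon n/2$ edges. After removing these edges, we can therefore still find a subdivision $H'$ of some $H\in\HH$. Since $H$ has no isolated vertices, $H'$ lies in $G-X$.

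Delete from $H'$ all edges that are incident with the vertices corresponding to $V(H)$. What remains is a linkage of at most $k$ paths, in which each of these vertices forms a path by itself. Replace it by an equivalent linkage in $G$ of order at most $C\log n$, and put the deleted edges back. This gives a subdivision of $H$ of order at most $C\log n$. \qed

\paragraph{Proof of Theorem \ref{theo:dense}:} A graph with $d(G)\ge c'(\HH)+\epsilon$ is $\epsilon$-far from being $\HH$-free, so Theorem \ref{theo:far} applies. \qed

\section{Concluding Remarks and Open Problems}\label{sec:concluding}

\begin{itemize}

\item Since Theorem \ref{theo:main} holds for all weights, the minimax theorem gives a random set $X$ that always has the stated property and contains each vertex with probability at most $\epsilon$. By taking the union of the sets obtained with $\epsilon/2^k$ for $k=1,2,\ldots$, one can also use a single set for all $k$. Applying the theorem to the line graph gives the analogous statement for edge deletions and edge disjoint paths.

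\item Suppose that no set of at most $\epsilon n$ vertices meets all subdivisions of a fixed graph $H$ in $G$. Then $G$ contains $\Omega(n/\log n)$ vertex disjoint subdivisions of $H$. To see this, remove subdivisions of logarithmic order one at a time. As long as at most $\epsilon n/2$ vertices have been removed, Theorem \ref{theo:main} with unit weights provides another one, as in the proof of Theorem \ref{theo:far}.

\item The factor $\log n$ enters our proof only through Claim \ref{clm:ldd}. Suppose that for every $\delta>0$, all induced subgraphs of $G$, with arbitrary weights, satisfy that claim with some radius $\rho(\delta)\ge1$. Then the same proof gives linkages of order $O(\rho(\delta))$, where $\delta$ and the implied constant depend only on $k$ and $\epsilon$.

\item Our dependence on $\epsilon$ is poor: the constant $C(k,\epsilon)$ that comes out of the proof is exponential in a power of $1/\epsilon$, with an exponent depending on $k$. For a single path and large $n$, the correct bound is of order $\frac1\epsilon\log n$. It would be very interesting to know whether this is the case for every fixed $k$.

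\item The short linkage in Theorem \ref{theo:main} may use vertices of $X$. This makes no difference in our applications, but we do not know whether it can always be found inside $G-X$. We also do not know whether each new path can be required to have the same length modulo $2$, or modulo any fixed integer, as the path it replaces.

\end{itemize}

\end{document}
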